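\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmma}[thm]{Lemma}
\newtheorem{ppsn}[thm]{Proposition}
\newtheorem{crlre}[thm]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\avg}{avg}

\title{Two-sided and unitary Pimsner--Popa bases\\ for extremal subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every finite index inclusion $N\subset M$ of $II_1$ factors has a Pimsner--Popa basis. Jones asked whether one finite family can serve as a basis on both sides. Extremality is necessary for this, and positive answers have been obtained for special classes, such as regular subfactors.

We prove that extremality is also sufficient. In particular, every irreducible subfactor of finite index has a two-sided basis. The number of elements can be bounded by a universal multiple of the index, which is the optimal order. We also show that every extremal subfactor has a two-sided basis whose elements are unitaries times a common scalar. The proofs treat the basic construction $M_1$ and the commutant $N'$ as a pair of factors on $L^2(M)$, and show that the only obstruction lies in their intersection.
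\end{abstract}

\noindent{\bf AMS Subject Classification No.:} 46L37, 46L10, 46L54.

\tableofcontents

\section{Introduction}

\subsection{Notation}
\begin{enumerate}
\item $N\subset M$ is an inclusion of $II_1$ factors with $d=[M:N]<\infty$, and $D=\lceil d\rceil$. Normalized traces are denoted by $\tau$, and the trace preserving conditional expectation onto $B$ by $E_B$.
\item $M_1=\langle M,e\rangle\subset B(L^2(M))$ is the basic construction, and $\Tr=d\tau$ on $M_1$. Thus $\Tr(xey)=\tau(xy)$ for $x,y\in M$, and $E_M(e)=d^{-1}$.
\item $Z=N'\cap M_1$. This algebra is finite-dimensional. For $z\in Z$ we put $z^\sharp=Jz^*J\in Z$, where $J$ is the modular conjugation of $M$.
\item For $m\in M$, let $L(m)=mem^*$ and $R(m)=m^*em$. For a finite family $\mathbf m=(m_i)$, let $L(\mathbf m)=\sum_iL(m_i)$ and $R(\mathbf m)=\sum_iR(m_i)$. We call these the two \emph{marginals} of $\mathbf m$.
\item A \emph{basis} is a finite family with $L(\mathbf m)=1$. Orthogonality is not required.
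\item The symbol $\avg$ denotes the arithmetic mean over a finite index set.
\end{enumerate}

\subsection{Motivation}

Pimsner and Popa \cite{PP} showed that finiteness of the Jones index \cite{Jo} amounts to the existence of a basis. A basis $\mathbf m$ is called \emph{two-sided} if its adjoint is a basis as well, that is,
\[
x=\sum_i m_iE_N(m_i^*x)=\sum_iE_N(xm_i^*)m_i\qquad(x\in M).
\]
The model is the existence of common representatives for the left and right cosets of a finite index subgroup. The following question is recorded in \cite{BGu1}.

\medskip
\noindent\textbf{Question (Jones).} Does every extremal subfactor of finite index, and in particular every irreducible one, have a two-sided basis?
\medskip

Bakshi and Gupta gave a positive answer for regular subfactors \cite{BGu1}, and for depth $2$ subfactors with simple relative commutant \cite{BGu2}. A related question of Popa \cite{Po19} asks whether an irreducible subfactor of integer index has an \emph{orthonormal} basis of unitaries. For this question we refer to \cite{CS,BGu2}, and for its role in quantum teleportation to \cite{CKL}. In a nearby direction, C\'aceres \cite{Ca} recently proved that for an extremal subfactor, the set of scalars of the form $E_N(p)$, with $p\in M$ a projection, depends only on the index. To our knowledge, the question of Jones has remained open.

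One difficulty is that the higher relative commutants need not contain a solution. If $d>4$ and they are generated by the Jones projections, then along a tunnel they generate a non-extremal subfactor \cite{PP}, which has no two-sided basis.

Our point of view resembles that of Bakshi and Guin \cite{BG}. They analyze a pair of subfactors by identifying the intersection and then measuring the relative position of the pair over it. None of their theorems is needed below, but we also consider an intersection, that of the pair
\[
\begin{matrix}
M_1&\subset&B(L^2(M))\\
\cup&&\cup\\
Z&\subset&N'.
\end{matrix}
\]
A family $\mathbf m$ is a two-sided basis exactly when the finite rank functional $T\mapsto\sum_i\langle T\widehat m_i,\widehat m_i\rangle$ restricts to $d$ times the normalized trace on both $M_1$ and $N'$. Extremality says that these two traces agree on the intersection $Z$. So the problem is to glue two functionals along $Z$, exactly and with finite rank.

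We do this by pushing the error back and forth between the two factors, into corners that shrink geometrically. Shrinking corners go back to the work of Fack and de la Harpe on commutators \cite{FH}, and the alternate filling resembles the spectral tetris of frame theory \cite{CFMWZ}. The norm estimate that keeps the process running combines Popa's free independence theorem \cite{Po14} with an argument of Haagerup and Pisier \cite{HP}.

\subsection{Statement of the main results}

\begin{thm}\label{main}
For an inclusion $N\subset M$ of $II_1$ factors of finite index $d$, the following are equivalent.
\begin{enumerate}
\item[(i)] $N\subset M$ is extremal.
\item[(ii)] There is a two-sided basis.
\item[(iii)] There is a two-sided basis with at most $6000\lceil d\rceil$ elements.
\item[(iv)] There is a basis of self-adjoint elements.
\item[(v)] There are unitaries $u_1,\dots,u_r\in M$ such that $(\sqrt{d/r}\,u_i)_i$ is a two-sided basis, that is,
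\[
\frac1r\sum_{i=1}^ru_ieu_i^*=\frac1r\sum_{i=1}^ru_i^*eu_i=\frac1d\,.
\]
\end{enumerate}
\end{thm}

No assumption is made on the factors or on the standard invariant. The support of each $L(m)$ has $\Tr$-value at most $1$, so any basis has at least $d$ elements. Hence $(iii)$ is sharp up to the constant, which we have not tried to optimize.

Part $(v)$ answers the version of Popa's question in which orthogonality is dropped, at every index. It does not answer the question for orthonormal bases, which would require $r=d$. It can also be read as an exact Dixmier averaging of the Jones projection. For averaging inside a single factor, an exact theorem is due to Wen, Fang and Yao \cite{WFY}.

Both $(iii)$ and $(v)$ come from the following result, in which one marginal is allowed to vary.

\begin{thm}\label{marginal}
Let $N\subset M$ be extremal. Suppose that $b=b^*\in M_1$ satisfies $\|b-1\|\le\frac12$ and $E_Z(b)=1$. Then there is a family $\mathbf m$ of $6000D$ elements of $M$ with $L(\mathbf m)=1$ and $R(\mathbf m)=b$.
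\end{thm}

\subsection{Outline of the paper}

Section \ref{prelim} identifies the obstruction carried by $Z$ and states the two theorems of Popa that we use. Section \ref{transfer} shows how to realize one marginal exactly while controlling the other in norm. Theorem \ref{marginal} is proved in Section \ref{twosided}. Section \ref{unitary} constructs the unitaries and completes the proof of Theorem \ref{main}. Section \ref{concl} lists the questions that remain.

\section{The pair $(M_1,N')$ and its intersection}\label{prelim}

\subsection{The two marginals}

We use the following identities without comment. For $m\in M$ and $x\in N$,
\begin{gather*}
R(m)=L(m^*),\qquad R(mx)=x^*R(m)x,\qquad L(mx)=mxx^*em^*,\\
mm^*=dE_M(L(m)).
\end{gather*}
The last one gives
\begin{equation}\label{norm}
\|R(m)\|\le\|m\|^2\le d\,\|L(m)\|.
\end{equation}
We also recall that $M_1e=Me$ \cite{PP}, and that $E_Z(x)=\tau(x)$ for $x\in N$, because $N$ is a factor commuting with $Z$.

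The subfactor is \emph{extremal} if the normalized traces of $N'$ and $M$ agree on $N'\cap M$. Irreducible subfactors are extremal. Extremality passes to corners $pNp\subset pMp$, to $M\subset M_1$ and to $N\subset M_1$ (see \cite{PP,PP2,Po94}). The normalized trace of $N'=JM_1J$ is given on $Z$ by $z\mapsto\tau(z^\sharp)$. Hence extremality is equivalent to
\begin{equation}\label{extremal}
\Tr(z^\sharp)=\Tr(z)\qquad(z\in Z).
\end{equation}
It also implies $E_{M'\cap M_1}(e)=d^{-1}$ \cite[Corollary 4.5]{PP}.

\begin{lmma}\label{flux}
Let $\mathbf m$ be a finite family in $M$.
\begin{enumerate}
\item[(i)] If $L(\mathbf m)=R(\mathbf m)=1$, then $N\subset M$ is extremal.
\item[(ii)] If $N\subset M$ is extremal and $E_Z(L(\mathbf m))$ is a scalar, then $E_Z(R(\mathbf m))$ is the same scalar.
\end{enumerate}
\end{lmma}
\begin{proof}
For $z\in Z$ and $m\in M$ we have
\[
\Tr(zL(m))=\langle z\widehat m,\widehat m\rangle=\langle z^\sharp J\widehat m,J\widehat m\rangle=\Tr(z^\sharp R(m)).
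\]
Sum over the family and compare with \eqref{extremal}.
\end{proof}

\begin{lmma}\label{support}
Let $q\in N$ and $f\in qM_1q$ be projections. There is a projection $g\in N$ with $f\le g\le q$ and $\tau(g)\le d^2\tau(f)$.
\end{lmma}
\begin{proof}
Let $g$ be the support of $E_N(f)$. Then $g\le q$, and $f\le g$ because $E_N$ is faithful. The projection $L^2(M_1)\to L^2(N)$ is right $N$-linear, and the closure of the image of $fL^2(M_1)$ contains $gL^2(N)$. Comparing dimensions over $N$ gives $\tau(g)\le[M_1:N]\,\tau(f)=d^2\tau(f)$.
\end{proof}

\subsection{Two theorems of Popa}

Let $\omega$ be a free ultrafilter on $\mathbb N$. We need the following special cases.

\begin{thm}[{\cite[Theorem 0.1]{Po14}}]\label{free}
Let $P\subset Q$ be $II_1$ factors of finite index and $C=P'\cap Q$, so that $(P^\omega)'\cap Q^\omega=C$. If $C\subset Q_0\subset Q^\omega$ is a separable von Neumann subalgebra, then there is a Haar unitary $w\in P^\omega$ such that $Q_0$ and $C\vee\{w\}''$ are free with amalgamation over $C$.
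\end{thm}

\begin{thm}[\cite{Po99}]\label{dixmier}
Let $P\subset Q$ be $II_1$ factors of finite index and $y\in Q$. Then $E_{P'\cap Q}(y)$ lies in the norm closed convex hull of $\{uyu^*:u\in\mathcal U(P)\}$.
\end{thm}

\section{Transferring a marginal to another corner}\label{transfer}

Since $Z$ is finite-dimensional, we regard it as a subalgebra of $M_1^\omega$, and we keep the notation $E_Z$ there. The first lemma adapts the free Khintchine inequality of \cite{HP}.

\begin{lmma}\label{khintchine}
Let $q\in N$ be a nonzero projection. Let $b_1,\dots,b_n$ be columns of the same finite height with entries in $M_1^\omega q$, and suppose that $E_Z(\sum_ib_i^*b_i)=c\,\tau(q)$ for a scalar $c$. Then there are unitaries $w_1,\dots,w_n\in(qNq)^\omega$ such that
\[
\Big\|\sum_i\zeta_ib_iw_i\Big\|\le\sqrt c+\Big\|\sum_ib_ib_i^*\Big\|^{1/2}
\]
for all complex numbers $\zeta_i$ of modulus one.
\end{lmma}
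\begin{proof}
The relative commutant of $qNq\subset qM_1q$ is $C=Zq$. The trace preserving expectation onto it is $E(y)=\tau(q)^{-1}E_Z(y)q$. Let $Q_0$ be generated by $C$ and the elements $b_j^*b_i$. Apply Theorem \ref{free} $n$ times, each time adjoining the unitaries already found. We obtain Haar unitaries $w_i\in(qNq)^\omega$ such that $Q_0$ and the algebras $C\vee\{w_i\}''$ are jointly free over $C$. Let $B$ be the algebra that they generate.

On $L^2(B)$, let $P_i^+$ be the projection onto the closed span of the reduced words whose first letter is a positive power of $w_i$. Define $P_i^-$ in the same way with negative powers. These $2n$ projections are mutually orthogonal and commute with $C$. They satisfy
\[
w_i=P_i^+w_i+w_iP_i^-,\qquad P_j^+yP_i^+=\delta_{ij}E(y)P_i^+\quad(y\in Q_0).
\]

Let each $b_i$ act on $L^2(B)$ by left multiplication, with values in columns over $L^2(M_1^\omega)$. The norm of $T=\sum_i\zeta_ib_iw_i$ can be computed in this way, since $T^*T\in B$. Write $T=T_++T_-$, where
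\[
T_+=\sum_i\zeta_ib_iP_i^+w_i,\qquad T_-=\sum_i\zeta_ib_iw_iP_i^-.
\]
As $C$ commutes with $w_i$ and $P_i^+$,
\[
T_+^*T_+=\sum_iE(b_i^*b_i)\,w_i^*P_i^+w_i\le\sum_iE(b_i^*b_i)=cq.
\]
The operator $T_-$ is the row $(b_i)_i$ composed with the column $(\zeta_iw_iP_i^-)_i$, and this column is a contraction. Hence $\|T_-\|^2\le\|\sum_ib_ib_i^*\|$.
\end{proof}

From now until the proof of Theorem \ref{main}, the subfactor is assumed to be extremal. The point of the next result is that the number of elements does not depend on the size of the corners.

\begin{ppsn}\label{link}
Let $p,q\in N$ be nonzero projections with $\tau(p)\le4\tau(q)$. Let $a\in M_1$ satisfy $0\le a\le p$ and $E_Z(a)=c\,\tau(q)$, where $0\le c\le\frac23$. Then there is a family $\mathbf m$ of $2000D$ elements of $pMq$ such that
\[
L(\mathbf m)=a,\qquad R(\mathbf m)\le\big(c+\tfrac16\big)q.
\]
\end{ppsn}
\begin{proof}
Put $n=42^2D$ and $K=12D$. We construct $n+K\le 2000D$ elements and pad the family with zeros.

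\smallskip
\noindent\textbf{Step 1: The first marginal.} We have $\Tr(p)=d\tau(p)\le n\Tr(eq)$. So there are partial isometries $V_1,\dots,V_n\in pM_1eq$, some possibly zero, with $\sum_iV_iV_i^*=p$. Write $a^{1/2}V_i=x_ie$ with $x_i\in pMq$. Then $L(\mathbf x)=a$ and $\sum_ix_ix_i^*=dE_M(a)\le d$.

Let $\zeta$ be a primitive $n$-th root of unity. For unitaries $w_i,w_l'\in qNq$, put
\begin{equation}\label{mix}
y_l=\frac1{\sqrt n}\sum_{i=1}^n\zeta^{il}x_iw_i,\qquad h_l=y_lw_l'\qquad(1\le l\le n).
\end{equation}
The Fourier matrix is unitary and $e$ commutes with $N$, so $L(\mathbf y)=L(\mathbf h)=a$ for every choice of these unitaries. By Lemma \ref{flux},
\begin{equation}\label{mean}
E_Z(R(\mathbf x))=E_Z(R(\mathbf y))=c\,\tau(q).
\end{equation}
The same identities hold when the unitaries are taken from $(qNq)^\omega$.

\smallskip
\noindent\textbf{Step 2: The second marginal, outside a small projection.} Apply Lemma \ref{khintchine} to $b_i=ex_i$. This gives $w_i\in(qNq)^\omega$ such that for all $l$,
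\[
\|ey_l\|\le\frac{\sqrt c+\sqrt d}{\sqrt n}\le\frac1{21}.
\]
Next let $b_l$ be the column of height $n$ with $ey_l$ in position $l$ and zeros elsewhere. Then $\|\sum_lb_lb_l^*\|=\max_l\|ey_l\|^2$. By \eqref{mean}, the lemma applies again and gives $w_l'\in(qNq)^\omega$ with
\[
\|R(\mathbf h)\|=\Big\|\sum_lb_lw_l'\Big\|^2\le\Big(\sqrt c+\frac1{21}\Big)^2<c+\frac1{12}.
\]
The last inequality uses $\sqrt c<\frac56$.

Lift the $w_i$ and $w_l'$ to sequences of unitaries in $qNq$. Along $\omega$, the trace of the spectral projection $f$ of $R(\mathbf h)$ for $(c+\frac1{12},\infty)$ tends to zero. Fix a term of the sequence for which $nKd^2\tau(f)\le\tau(q)$. From now on, $\mathbf h$ denotes the corresponding family \eqref{mix} in $pMq$. Lemma \ref{support} gives a projection $g\in N$ with $f\le g\le q$ and $nK\tau(g)\le\tau(q)$. The family $\mathbf m'=(h_l(q-g))_l$ then satisfies
\[
L(\mathbf m')=a-a',\qquad R(\mathbf m')=(q-g)R(\mathbf h)(q-g)\le\big(c+\tfrac1{12}\big)q,
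\]
where $a'=\sum_lL(h_lg)$ and $0\le a'\le a$.

\smallskip
\noindent\textbf{Step 3: Spreading the remainder.} Since $nK\tau(g)\le\tau(q)$, there are partial isometries $v_{lt}\in qNq$, for $1\le l\le n$ and $1\le t\le K$, with $v_{lt}v_{lt}^*=g$ and mutually orthogonal initial projections. Put
\[
m_t''=\frac1{\sqrt K}\sum_{l=1}^nh_lv_{lt}.
\]
Then $L(m_t'')=a'/K$, so $\|R(m_t'')\|\le d/K\le\frac1{12}$ by \eqref{norm}. Moreover, $R(m_t'')$ is supported under $\sum_lv_{lt}^*v_{lt}$, and these projections are orthogonal for distinct $t$. Hence $L(\mathbf m'')=a'$ and $R(\mathbf m'')\le\frac1{12}q$. The union of $\mathbf m'$ and $\mathbf m''$ is the required family.
\end{proof}

\section{Construction of two-sided bases}\label{twosided}

\begin{proof}[Proof of Theorem \ref{marginal}]
Let $\theta_j=1$ for odd $j$, and $\theta_j=\frac12$ for even $j\ge2$. Choose a partition of unity $p_1,p_3,p_5,\dots$ by projections of $N$ with traces $\frac34,\frac3{16},\frac3{64},\dots$. Put $p_0=1$ and $p_{2i}=p_{2i-1}$ for $i\ge1$. Then
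\[
\theta_j\tau(p_j)=3\cdot2^{-j-1}\quad(j\ge1),\qquad\tau(p_j)\le4\tau(p_{j+1})\quad(j\ge0).
\]

We construct inductively elements $a_j\in M_1$ with
\begin{equation}\label{induct}
0\le a_j\le p_j,\qquad E_Z(a_j)=2^{-j-1},
\end{equation}
starting from $a_0=b-\frac12$. Given $a_j$, apply Proposition \ref{link} with $p=p_j$ and $q=p_{j+1}$. Here
\[
c=\frac{2^{-j-1}}{\tau(p_{j+1})}=\frac23\theta_{j+1},\qquad\text{so}\qquad c+\frac16\le\theta_{j+1}.
\]
We obtain a family $\mathbf m^{(j)}=(m_i^{(j)})_{1\le i\le2000D}$ in $p_jMp_{j+1}$ such that
\[
L(\mathbf m^{(j)})=a_j,\qquad r_j:=R(\mathbf m^{(j)})\le\theta_{j+1}p_{j+1}.
\]
Set $a_{j+1}=\theta_{j+1}p_{j+1}-r_j$. Then $0\le a_{j+1}\le p_{j+1}$. By Lemma \ref{flux}, $E_Z(a_{j+1})=3\cdot2^{-j-2}-2^{-j-1}=2^{-j-2}$. This proves \eqref{induct} for $j+1$.

We now combine these infinitely many families into three. For $1\le i\le2000D$, let
\[
x_i=(m_i^{(0)})^*,\qquad y_i=\sum_{j\ \mathrm{odd}}m_i^{(j)},\qquad z_i=\sum_{j\ge2\ \mathrm{even}}(m_i^{(j)})^*.
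\]
By \eqref{norm}, all the summands have norm at most $\sqrt d$. Within each sum, their left supports lie under mutually orthogonal projections of $N$, and so do their right supports. Hence the sums converge $*$-strongly in $M$. These projections commute with $e$, so all cross terms vanish in both marginals. The union $\mathbf m$ of $\mathbf x$, $\mathbf y$ and $\mathbf z$ therefore satisfies
\begin{align*}
L(\mathbf m)&=\sum_{j\ \mathrm{odd}}(r_{j-1}+a_j)=\sum_{j\ \mathrm{odd}}p_j=1,\\
R(\mathbf m)&=a_0+\sum_{j\ge2\ \mathrm{even}}(r_{j-1}+a_j)=a_0+\frac12\sum_{j\ge2\ \mathrm{even}}p_j=b.\qedhere
\end{align*}
\end{proof}

The case $b=1$ answers the question of Jones.

\section{Bases of unitaries}\label{unitary}

Put $k=6000D$. Theorem \ref{dixmier} gives averages of unitary conjugates of $e$ that are close to $d^{-1}$. We cancel the remaining error by varying $b$ in Theorem \ref{marginal}. It is essential here that $k$ does not depend on $b$.

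\subsection{A dilation}

For a matrix $S$ over $M$, let $L(S)=\sum_{i,j}L(S_{ij})$.

\begin{lmma}\label{dilation}
Let $z=z^*\in M_1$ satisfy $\|z\|\le\frac12$ and $E_M(z)=E_Z(z)=0$. There is a unitary $S(z)\in M_{k+1}(\mathbb C)\otimes M$ such that
\[
d\,L(S(z))=3+z+(k-2)\,de.
\]
\end{lmma}
\begin{proof}
By Theorem \ref{marginal}, choose $m_1,\dots,m_k$ with $L(\mathbf m)=1$ and $R(\mathbf m)=1+z$. Applying $E_M$ gives $\sum_im_im_i^*=\sum_im_i^*m_i=d$. The row $v=d^{-1/2}(m_1,\dots,m_k)$ thus satisfies $vv^*=1$, and
\[
S(z)=\begin{pmatrix}0&v\\v^*&1-v^*v\end{pmatrix}
\]
is a self-adjoint unitary. Its first row and first column contribute $d^{-1}(2+z)$ to $L(S(z))$. The remaining entries contribute
\[
\sum_{i,j}\Big(\delta_{ij}-\frac{m_i^*m_j}d\Big)e\Big(\delta_{ij}-\frac{m_j^*m_i}d\Big)
=ke-2e+\frac1{d^2}\sum_im_i^*L(\mathbf m)m_i=(k-2)e+\frac1d.\qedhere
\]
\end{proof}

\subsection{Removing the condition on the intersection}

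The error that we must cancel need not be orthogonal to $Z$. We get around this by conjugating $Z$. Consider the real Banach space
\[
\mathcal W=\{y=y^*\in M_1:\ E_M(y)=0,\ E_{M'\cap M_1}(y)=0\}.
\]
It contains $de-1$. It is weakly closed and invariant under conjugation by $\mathcal U(M)$. It is therefore invariant under $E_Z$, because $E_Z(y)$ is a weak limit of averages of conjugates of $y$ by $\mathcal U(N)$.

\begin{lmma}\label{split}
There are finitely many unitaries $w_s\in M$ and a constant $C>0$ such that every $y\in\mathcal W$ can be written as
\[
y=\avg_s\,w_sz_sw_s^*,\qquad z_s\in\mathcal W,\quad E_Z(z_s)=0,\quad\|z_s\|\le C\|y\|.
\]
\end{lmma}
\begin{proof}
Every projection of $M$ is unitarily conjugate to a projection of $N$. Hence
\[
\bigcap_{w\in\mathcal U(M)}wZw^*=M'\cap M_1.
\]
As $Z$ is finite-dimensional, finitely many $w_s$ already give this intersection. Define a finite rank operator $T$ on $\mathcal W$ by
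\[
T(y)=\avg_s\,w_sE_Z(w_s^*yw_s)w_s^*.
\]
On $L^2(M_1)$, this formula is an average of orthogonal projections. So $T(y)=y$ forces $y\in w_sZw_s^*$ for every $s$, and then $y\in M'\cap\mathcal W=\{0\}$. Thus $1-T$ is injective. Since $T$ has finite rank, $1-T$ has a bounded inverse on $\mathcal W$. With $y'=(1-T)^{-1}y$, take
\[
z_s=w_s^*y'w_s-E_Z(w_s^*y'w_s).\qedhere
\]
\end{proof}

\subsection{Exact averaging of the Jones projection}

\begin{lmma}\label{matrices}
There are finitely many unitaries $S_\alpha\in M_{k+1}(\mathbb C)\otimes M$ such that $\avg_\alpha d\,L(S_\alpha)=k+1$.
\end{lmma}
\begin{proof}
Let $w_s$ and $C$ be as in Lemma \ref{split}. Apply Theorem \ref{dixmier} to $M\subset M_1$ and the element $\avg_sw_s(de-1)w_s^*\in\mathcal W$. Taking rational weights and repeating terms, we find finitely many unitaries $t_j\in M$ such that
\[
y=\avg_{j,s}\,t_jw_s(de-1)w_s^*t_j^*\in\mathcal W
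\]
satisfies $C(k-2)\|y\|\le\frac12$. For each $j$, Lemma \ref{split} gives
\[
-(k-2)\,t_j^*yt_j=\avg_s\,w_sz_{js}w_s^*,
\]
where each $z_{js}$ satisfies the hypotheses of Lemma \ref{dilation}. Put $S_{js}=(1\otimes t_jw_s)S(z_{js})$. Then
\begin{align*}
\avg_{j,s}\,d\,L(S_{js})&=\avg_{j,s}\,t_jw_s\big(3+z_{js}+(k-2)de\big)w_s^*t_j^*\\
&=3-(k-2)y+(k-2)(1+y)=k+1.\qedhere
\end{align*}
\end{proof}

\begin{ppsn}\label{average}
There are finitely many unitaries $v_i\in M$ with $\avg_iv_iev_i^*=d^{-1}$.
\end{ppsn}
\begin{proof}
A unital copy of $M_{k+1}(\mathbb C)$ in $N$ gives a decomposition
\[
(N\subset M)=M_{k+1}(\mathbb C)\otimes(P\subset Q),\qquad e=1\otimes e_P,
\]
where $P\subset Q$ is extremal of the same index $d$. Lemma \ref{matrices}, applied to $P\subset Q$, gives unitaries $S_\alpha\in M_{k+1}(\mathbb C)\otimes Q=M$. Let $\sigma$ run through the $(k+1)^2$ Weyl unitaries of $M_{k+1}(\mathbb C)$. Averaging the conjugations by these unitaries gives the normalized partial trace. Hence
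\[
\avg_{\alpha,\sigma}\,\sigma S_\alpha eS_\alpha^*\sigma^*
=1\otimes\frac1{k+1}\avg_\alpha\sum_{i,j}(S_\alpha)_{ij}\,e_P\,(S_\alpha)_{ij}^*=\frac1d.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{marginal} gives $(i)\Rightarrow(iii)$, and Lemma \ref{flux} gives $(ii)\Rightarrow(i)$. Each of $(iii)$, $(iv)$ and $(v)$ clearly implies $(ii)$.

For $(ii)\Rightarrow(iv)$, take the real and imaginary parts of a two-sided basis, and use
\[
L(\operatorname{Re}m)+L(\operatorname{Im}m)=\tfrac12\big(L(m)+R(m)\big).
\]

For $(i)\Rightarrow(v)$, let $v_i$ be as in Proposition \ref{average} and put $u_{ij}=v_i^*v_j$. Then
\[
\avg_{i,j}\,u_{ij}eu_{ij}^*=\avg_i\,v_i^*d^{-1}v_i=d^{-1}.
\]
Since $u_{ij}^*=u_{ji}$, the adjoint family has the same average.
\end{proof}

\begin{crlre}
Let $N\subset M$ be extremal. There are unitaries $u_1,\dots,u_r\in M$ such that for every tracial von Neumann algebra $B\supset M$,
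\[
E_{M'\cap B}(y)=\frac1r\sum_{i=1}^ru_iyu_i^*\qquad(y\in N'\cap B).
\]
In particular, one finite average implements all the expectations $N'\cap M_j\to M'\cap M_j$ in the Jones tower.
\end{crlre}
\begin{proof}
Take $u_i$ from Theorem \ref{main}$(v)$, and let $m_i=\sqrt{d/r}\,u_i$. For $x\in M$ and $y\in N'\cap B$,
\[
x\sum_im_iym_i^*=\sum_{i,j}m_j\,y\,E_N(m_j^*xm_i)\,m_i^*=\sum_jm_jym_j^*x.
\]
So the average lies in $M'\cap B$. It has the same expectation onto $M'\cap B$ as $y$, because each $u_i$ lies in $M$.
\end{proof}

\section{Concluding remarks: open questions and perspective}\label{concl}

The existence of two-sided bases is now decided by extremality alone. What remains concerns their size. Our method needs spare elements at every step, so it says nothing about bases of the smallest possible cardinality.

\smallskip
\noindent\textbf{Open Problem 1:} Does every extremal subfactor have a two-sided basis with $\lceil d\rceil$ elements?

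\smallskip
The number $r$ in Theorem \ref{main}$(v)$ depends on the constant of Lemma \ref{split}, which we have not estimated.

\smallskip
\noindent\textbf{Open Problem 2:} Can $r$ be bounded by a universal multiple of $d$? For irreducible subfactors of integer index, can one take $r=d$? The second part is the question of Popa \cite{Po19}.

\end{document}
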